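\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\Span}{\operatorname{Span}}

\begin{document}

\title{Algebraic independence up to polynomial degree for real and $p$-adic logarithms of almost all integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
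We prove that, for all but $O_r(H^{r-1/(8r)}\log^2H)$ of the $r$-tuples of positive integers $a_1,\ldots,a_r\leqslant H$, the numbers $\log a_1,\ldots,\log a_r$ satisfy no algebraic relation over $\Q$ of degree at most $H^{1/(40r)}$.
No restriction is placed on the coefficients of the relation.
This establishes the conjecture on algebraic independence of logarithms for almost all tuples of integers, or of primes, up to a degree that is a power of the height.
The same result holds for $p$-adic logarithms.
We also prove that, given finitely many complex numbers, for almost all primes $q$ the number $\log q$ is not a rational function in them, over $\Q$, of degree at most $\exp(q^{\eta})$, where $\eta>0$ depends only on how many numbers are given.
The proofs combine a combinatorial lemma of Erd\H{o}s--Stewart--Tijdeman (1988) with non-explicit linear forms and Fischler's refinement of Siegel's criterion.
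\end{abstract}

\section{Introduction}

Linear relations between logarithms of algebraic numbers are completely described by Baker's theorem \cite{Bak1975}, and by Brumer's theorem \cite{Bru1967} in the $p$-adic case.
Much less is known about relations of higher degree.
The expected answer is one of the central open problems of transcendental number theory (see \cite[Conjecture 1.15]{Wal2000}):

\begin{conjecture}\label{conj}
Logarithms of algebraic numbers that are linearly independent over $\Q$ are algebraically independent over $\Q$.
\end{conjecture}

It is not even known that two algebraically independent logarithms exist.
For relations of degree two, Roy and Waldschmidt obtained the following result.

\begin{theorem}[Roy--Waldschmidt \cite{RW1997}, 1997]
Let $\lambda_1,\ldots,\lambda_r$ be $\Q$-linearly independent logarithms of algebraic numbers that generate a field of transcendence degree $1$.
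Then no nonzero quadratic form with rational coefficients vanishes at $(\lambda_1,\ldots,\lambda_r)$.
\end{theorem}

A second line of work concerns logarithms of special rational numbers.
Siegel's method for $G$-functions \cite{Sie1929}, as developed by Galochkin \cite{Gal1974} and Bombieri \cite{Bom1981}, shows that
\[
\log(1+1/a),\ \log(1+2/a),\ \ldots,\ \log(1+r/a)
\]
satisfy no relation of a given degree once the integer $a$ is large enough.
The degree reached in this way grows only like a power of $\log a$.
In 2024, Calegari, Dimitrov and Tang treated products of two logarithms by means of their arithmetic holonomy bounds:

\begin{theorem}[Calegari--Dimitrov--Tang \cite{CDT2024}, 2024]
Let $a,b$ be distinct positive integers with $|a/b-1|<10^{-6}$.
Then the numbers
\[
1,\quad \log(1+1/a),\quad \log(1+1/b),\quad \log(1+1/a)\log(1+1/b)
\]
are linearly independent over $\Q$.
\end{theorem}

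Both of these results need arguments that are very close to $1$.
We also mention the recent works \cite{LJZ2026,Chu2026} on optimal measures for logarithms of rational numbers, which concern linear forms.

The purpose of this paper is to prove Conjecture \ref{conj} for almost all tuples of integers, up to a degree that grows like a power of their size.
We say that numbers $\lambda_1,\ldots,\lambda_r$ \emph{satisfy a relation of degree at most $D$} if $P(\lambda_1,\ldots,\lambda_r)=0$ for some nonzero $P\in\Q[X_1,\ldots,X_r]$ of total degree at most $D$.
Our main theorems are the following.

\begin{theorem}\label{mainthm}
There is an absolute constant $C$ with the following property.
For any integers $r\geqslant1$, $D\geqslant1$ and $H\geqslant3$, the number of tuples $(a_1,\ldots,a_r)\in\{1,\ldots,H\}^r$ such that $\log a_1,\ldots,\log a_r$ satisfy a relation of degree at most $D$ does not exceed
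\begin{equation}\label{mainbound}
C\, r^2D^5\, H^{r-\frac1{4r}}\log^2H.
\end{equation}
\end{theorem}

\begin{theorem}\label{mainthm_p}
Let $p$ be a prime number.
For any integers $r\geqslant1$, $D\geqslant1$ and $H\geqslant3$, the number of tuples $(a_1,\ldots,a_r)\in\{1,\ldots,H\}^r$ with $p\nmid a_1\cdots a_r$ such that $\log_p a_1,\ldots,\log_p a_r$ satisfy a relation of degree at most $D$ does not exceed \eqref{mainbound}, where now $C$ depends only on $p$.
\end{theorem}

The relation may vary with the tuple, and its coefficients may be arbitrarily large.
For $D=\lfloor H^{1/(40r)}\rfloor$ the bound \eqref{mainbound} is $O_r(H^{r-1/(8r)}\log^2H)$.
Since this saves a power of $H$, the conclusion also applies to almost all tuples of primes.
(There are always at least $H^{r-1}$ exceptions in Theorem \ref{mainthm}, namely the tuples with $a_1=1$.)
To our knowledge, even the following existence statement is new, already for $r=2$.

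\begin{corollary}\label{cor}
For any $r\geqslant1$ and any sufficiently large integer $D\geqslant D_0(r)$, there are primes $q_1,\ldots,q_r\leqslant D^{21r}$ such that $\log q_1,\ldots,\log q_r$ satisfy no relation of degree at most $D$.
\end{corollary}

We deduce the main theorems from a statement in which the other numbers are arbitrary.
To cover both cases at once, let $v$ be either $\infty$ or a prime $p$.
We write $\CC_\infty=\CC$ and $\log_\infty=\log$.
We denote by $I_v(H)$ the set of integers in $[1,H]$, with the multiples of $p$ removed if $v=p$.

\begin{definition}
Let $\bt=(\theta_1,\ldots,\theta_t)\in\CC_v^t$ with $t\geqslant0$, and let $D,E\geqslant1$ be real numbers.
A number $\lambda\in\CC_v$ is \emph{$(D,E)$-algebraic over $\bt$} if there is a polynomial $P\in\Q[T_1,\ldots,T_t,X]$, of degree at most $D$ in $X$ and of total degree at most $E$ in $T_1,\ldots,T_t$, such that $P(\bt,X)\in\CC_v[X]$ is nonzero and $P(\bt,\lambda)=0$.
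\end{definition}

\begin{theorem}\label{thm_rel}
Let $r\geqslant1$ and $H\geqslant3$ be integers, let $D,E\geqslant1$, and let $\bt\in\CC_v^{r-1}$.
The number of $a\in I_v(H)$ such that $\log_va$ is $(D,E)$-algebraic over $\bt$ does not exceed
\[
C\,rD^4E\,H^{1-\frac1{4r}}\log^2H,
\]
where $C$ depends only on $v$.
\end{theorem}

For logarithms of primes, the degree in $\bt$ can be taken much larger.

\begin{theorem}\label{thm_primes}
Let $r\geqslant1$ and $\eta=1/(40r)$.
For any integer $y\geqslant y_0(v,r)$ and any $\bt\in\CC_v^{r-1}$, there are at most $y^{1-\eta}$ primes $q\in I_v(y)$ such that $\log_vq$ is $(y^\eta,\exp(y^\eta))$-algebraic over $\bt$.
\end{theorem}

For example, for almost all primes $q$, the number $\log q$ is not the value at $(\pi,e,\log2)$ of a rational function over $\Q$ of degree at most $\exp(q^{1/160})$.

We are not able to remove the bounds on the degrees.
In particular, Conjecture \ref{conj} itself, and the existence of two algebraically independent logarithms, remain open.

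\subsection{Notation}

The letters $p$ and $q$ are reserved for primes.
The absolute value on $\CC_v$ is written $|\cdot|_v$, with $|p|_p=1/p$, and $|\cdot|$ means $|\cdot|_\infty$.
The $p$-adic logarithm $\log_p\colon\Z_p^\times\to\Z_p$ is the homomorphism given by the usual power series on $1+p\Z_p$.
We put $d_n=\operatorname{lcm}(1,\ldots,n)$ and $d_0=1$, and we use Hanson's bound $d_n\leqslant3^n$ \cite{Han1972}.
The constants $C_1,C_2,\ldots$ are positive and depend only on $v$.

For $\lambda_1,\ldots,\lambda_g\in\CC_v$ and a positive integer $m$, we define
\[
h_m(\lambda_1,\ldots,\lambda_g):=\dim_\Q\Span_\Q\left\{\lambda_1^{\mu_1}\cdots\lambda_g^{\mu_g}~\middle|~0\leqslant\mu_1,\ldots,\mu_g<m\right\}.
\]

\subsection{An outline of the proof of Theorem \ref{mainthm}}

Take $r=2$ and fix $a_1$.
Let $\mathcal A$ be the set of integers $a\leqslant H$ such that $\log a$ is $(D,D)$-algebraic over $\log a_1$.
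Suppose that $\mathcal A$ has considerably more than $mH^{7/8}$ elements, where $m$ is a parameter.
The argument has three steps.
\begin{itemize}
\item By the pigeonhole principle, there are distinct integers $b_1,\ldots,b_8$ and $m^8$ integers $x$ such that $x+b_1,\ldots,x+b_8\in\mathcal A$.
Thus a hypothesis on the single function $\log x$ becomes a hypothesis on eight algebraically independent functions $\log(x+b_i)$, at many points.
\item Let $h(x)=h_m(\log(x+b_1),\ldots,\log(x+b_8))$.
At each of our points, the eight logarithms are algebraic over $\Q(\log a_1)$, and this gives $h(x)\leqslant8D^9m$.
\item We construct a polynomial in $x$ and the $\log(x+b_i)$ that is very small on a disc containing the points.
Its derivatives give small linear forms in the monomials in the logarithms.
At one point at least, these forms have the nonvanishing property needed for a linear independence criterion.
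At that point, $h(x)$ is at least a constant times $m^4/\sqrt{\log H}$.
\end{itemize}
The two estimates for $h(x)$ contradict each other as soon as $m$ exceeds a constant times $D^3\log H$.

The individual tools are known.
The first step is the lemma with which Erd\H{o}s, Stewart and Tijdeman \cite{EST1988} produced $S$-unit equations with many solutions.
Auxiliary functions that are small on a disc, with no prescribed zeros, go back to Waldschmidt \cite{Wal1981}.
The third step follows the scheme of Fischler's work on odd zeta values \cite{Fis2026}: non-explicit linear forms, an economical common denominator, an argument of Shidlovsky type, and a refined form of Siegel's criterion.
Here the large number of points is what allows us to use only derivatives of low order.

\subsection{Comparison of the $p$-adic case with the classical case}

The linear forms are defined by the same formula in the two cases, and their arithmetic and nonvanishing properties do not involve $v$.
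The difference lies in the meaning of a disc.
In the classical case we work with integers whose ratios are close to $1$, and we make the first Taylor coefficients of the auxiliary function small.
In the $p$-adic case we work with integers in one residue class modulo $p^2$, and we make these coefficients divisible by a large power of $p$.
We therefore treat the two cases together, except in Section \ref{Sect_est}.

\subsection{Structure of the paper}

Section \ref{Sect_crit} contains the linear independence criterion.
In Section \ref{Sect_setup}, we fix the parameters and define the linear forms.
Their arithmetic properties are proved in Section \ref{Sect_arith}, their smallness in Section \ref{Sect_est}, and their nonvanishing property in Section \ref{Sect_nonv}.
In Section \ref{Sect_dim}, we obtain lower and upper bounds for the dimensions $h_m$.
Theorems \ref{mainthm}, \ref{mainthm_p} and \ref{thm_rel} are proved in Section \ref{Sect_proof}, and Theorem \ref{thm_primes} in Section \ref{Sect_primes}.

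\section{A linear independence criterion}\label{Sect_crit}

Siegel's criterion \cite{Sie1929} asks for a complete system of independent linear forms.
Fischler \cite[Proposition 1]{Fis2026} observed that it is enough for the forms to detect a single coordinate.
We need a slightly weaker form of his result, together with its $p$-adic analogue, and we include the short proof.

\begin{lemma}\label{criterion}
Let $\boldsymbol\xi=(\xi_1,\ldots,\xi_K)\in\CC_v^K$ with $\xi_1=1$, let $\alpha\in\mathbb R$, and let $\beta>0$.
Suppose that for infinitely many positive integers $n$ there is a finite set $\mathcal L_n$ of linear forms in $K$ variables such that\textup{:}
\begin{itemize}
\item the coefficients of every $\Lambda\in\mathcal L_n$ are integers of absolute value at most $e^{\beta n}$\textup{;}
\item $|\Lambda(\boldsymbol\xi)|_v\leqslant e^{-\alpha n}$ for every $\Lambda\in\mathcal L_n$\textup{;}
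\item $1\in\Span_\Q\{\Lambda(\boldsymbol\xi)\mid\Lambda\in\mathcal L_n\}$.
\end{itemize}
Then $\dim_\Q\Span_\Q(\xi_1,\ldots,\xi_K)\geqslant\alpha/\beta$.
\end{lemma}

\begin{proof}
Let $h$ be this dimension.
The group $\Z\xi_1+\cdots+\Z\xi_K$ is free of rank $h$, and we fix a basis of it.
In this basis, the numbers $1$ and $\Lambda(\boldsymbol\xi)$, for $\Lambda\in\mathcal L_n$, have integer coordinates of size $O(e^{\beta n})$.
Here and below the implied constants do not depend on $n$.

Among the numbers $\Lambda(\boldsymbol\xi)$, choose a basis $y_1,\ldots,y_s$ of their $\Q$-span.
Then $1\leqslant s\leqslant h$, and $1$ is a rational linear combination of $y_1,\ldots,y_s$.
Applying Cramer's rule with a nonzero $s\times s$ minor of the matrix of coordinates of $y_1,\ldots,y_s$, we obtain
\[
u_0=u_1y_1+\cdots+u_sy_s,
\]
where $u_0\neq0$ and $u_0,\ldots,u_s$ are integers of size $O(e^{h\beta n})$.
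If $v=\infty$, then $1\leqslant|u_0|=O(e^{h\beta n-\alpha n})$.
If $v=p$, then $|u_0|^{-1}\leqslant|u_0|_p\leqslant e^{-\alpha n}$.
In both cases, letting $n\to\infty$ gives $h\beta\geqslant\alpha$.
\end{proof}

\section{Setup for the proof}\label{Sect_setup}

In this section we attach linear forms to an arbitrary polynomial $P$.
The polynomial will be chosen in Section \ref{Sect_est}.

\subsection{Parameters}\label{Sub_param}

Fix an integer $H\geqslant3$.
We partition $I_v(H)$ into \emph{clusters}.
If $v=\infty$, the clusters are the nonempty sets of the form
\[
I_\infty(H)\cap\left[A,\tfrac98A\right),\qquad A=(9/8)^l,\quad l=0,1,2,\ldots.
\]
If $v=p$, they are the nonempty intersections of $I_p(H)$ with the residue classes modulo $p^2$.
In both cases there are at most $C_1\log H$ clusters.

Fix positive integers $B$ and $m$, and put
\[
K:=m^B,\qquad L:=B\log H,\qquad\omega:=\left\lfloor\sqrt{KL}\right\rfloor.
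\]
Until the end of Section \ref{Sect_nonv}, we assume that we are given distinct integers $b_1=0,b_2,\ldots,b_B$ and distinct integers $x_1,\ldots,x_K$ such that
\begin{equation}\label{hyp}
\text{the integers }a_{i,j}:=x_j+b_i\quad(1\leqslant i\leqslant B,\ 1\leqslant j\leqslant K)\ \text{ all lie in one cluster.}
\end{equation}
In particular, $x_j=a_{1,j}$ lies in this cluster, and we have $B\leqslant H$, $m\leqslant K\leqslant H$ and $L>1$.
We write
\[
\bl_j:=(\log_va_{1,j},\ldots,\log_va_{B,j}).
\]
The positive integer $n$ will tend to infinity while all these data remain fixed.

\subsection{Polynomials and their derivatives}

Let $\bX=(X_1,\ldots,X_B)$.
Let $\mathcal P_n$ be the set of polynomials $P\in\Z[x,\bX]$ of degree less than $n$ in $x$ and of degree less than $m$ in each $X_i$.
Such a polynomial has $Kn$ coefficients.
We associate with it the function
\[
F_P(x):=P\big(x,\log_v(x+b_1),\ldots,\log_v(x+b_B)\big),
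\]
which is analytic near each $x_j$.
Consider the derivation
\[
\nabla:=\frac{\partial}{\partial x}+\sum_{i=1}^B\frac1{x+b_i}\frac{\partial}{\partial X_i}
\]
of the ring $\Q(x)[\bX]$.
It does not increase the degree in any $X_i$.
By the chain rule, we have $F_P^{(k)}(x_j)=(\nabla^kP)(x_j,\bl_j)$.
For the same reason, we have the following identity of power series in $w$:
\begin{equation}\label{taylor}
\sum_{k=0}^\infty(\nabla^kP)(x_j,\bX)\frac{w^k}{k!}
=P\left(x_j+w,\ X_1+\log\Big(1+\frac w{a_{1,j}}\Big),\ldots,X_B+\log\Big(1+\frac w{a_{B,j}}\Big)\right).
\end{equation}

\subsection{Linear forms}

For $1\leqslant j\leqslant K$, define the positive integer
\begin{equation}\label{def_delta}
\delta_{n,j}:=(a_{1,j}\cdots a_{B,j})^{2n}\prod_{s=1}^{Bm}d_{\lfloor2n/s\rfloor}.
\end{equation}
For $P\in\mathcal P_n$, $1\leqslant j\leqslant K$ and $0\leqslant k\leqslant2n$, we put
\[
\Lambda_{j,k}(\bX):=\frac{\delta_{n,j}}{k!}\,(\nabla^kP)(x_j,\bX)\in\Q[\bX].
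\]
We regard $\Lambda_{j,k}$ as a linear form in the $K$ monomials $X_1^{\mu_1}\cdots X_B^{\mu_B}$ with $0\leqslant\mu_i<m$.
Its value at $\bl_j$ is
\begin{equation}\label{value}
\Lambda_{j,k}(\bl_j)=\delta_{n,j}\,\frac{F_P^{(k)}(x_j)}{k!}.
\end{equation}

\section{Arithmetic properties}\label{Sect_arith}

The obvious common denominator for the first $2n$ Taylor coefficients of a product of $Bm$ logarithms involves $d_{2n}^{Bm}$.
It is well known that most of this factor can be removed (compare \cite[\S3.3]{Fis2026}), and this explains the shape of \eqref{def_delta}.

\begin{lemma}\label{lem_arith}
Let $P\in\mathcal P_n$ have coefficients of absolute value at most $Q$.
For $1\leqslant j\leqslant K$ and $0\leqslant k\leqslant2n$, the coefficients of $\Lambda_{j,k}$ are integers of absolute value at most
\[
\delta_{n,j}\cdot2^{Bm}Kn\,(8H)^nQ.
\]
Moreover, we have $\delta_{n,j}\leqslant e^{9Ln}$.
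\end{lemma}

\begin{proof}
Expand the right-hand side of \eqref{taylor}.
The coefficient of $w^k$ is a linear combination, with coefficients in $\Z[\bX]$, of numbers of the form
\[
\frac1{l_1\cdots l_g\cdot a_{i_1,j}^{l_1}\cdots a_{i_g,j}^{l_g}},\qquad0\leqslant g\leqslant Bm,\quad l_1\geqslant\cdots\geqslant l_g\geqslant1,\quad l_1+\cdots+l_g\leqslant k.
\]
Since $sl_s\leqslant k\leqslant2n$, the integer $l_s$ divides $d_{\lfloor2n/s\rfloor}$.
The product of the powers of the $a_{i,j}$ divides $(a_{1,j}\cdots a_{B,j})^{2n}$.
Hence $\Lambda_{j,k}\in\Z[\bX]$.

For complex numbers with $|w|\leqslant1/2$ and $|X_i|\leqslant1$, we have $|x_j+w|\leqslant2H$ and $|X_i+\log(1+w/a_{i,j})|\leqslant1+\log2<2$.
So the right-hand side of \eqref{taylor} is at most $KnQ(2H)^n2^{Bm}$ in absolute value.
By Cauchy's inequality, the coefficients of $(\nabla^kP)(x_j,\bX)/k!$ are at most $2^k\leqslant4^n$ times this quantity.
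This is the stated bound.

Finally, since $Bm\leqslant H^2$ and $L\geqslant\log H>1$, we have
\[
\log\delta_{n,j}\leqslant2nL+2n\big(1+\log(Bm)\big)\log3\leqslant(2+6\log3)Ln<9Ln.\qedhere
\]
\end{proof}

\section{Archimedean and $p$-adic estimates}\label{Sect_est}

We now choose the polynomial $P$.
Put $\varrho=4$ if $v=\infty$, and $\varrho=p$ if $v=p$.

\begin{lemma}\label{lem_aux}
For any sufficiently large $n$, there is a nonzero $P\in\mathcal P_n$, with coefficients of absolute value at most $\varrho^{Ln}$, such that
\begin{equation}\label{small}
\left|\frac{F_P^{(k)}(x_j)}{k!}\right|_v\leqslant2^{-\omega n}e^{C_2Ln}\qquad(1\leqslant j\leqslant K,\ 0\leqslant k\leqslant2n).
\end{equation}
\end{lemma}

\begin{proof}
Put $N=\omega n$ and $Q=\lfloor\varrho^{Ln}\rfloor$.
The number of polynomials in $\mathcal P_n$ with coefficients in $\{0,1,\ldots,Q\}$ is
\begin{equation}\label{count}
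(Q+1)^{Kn}>\varrho^{KLn^2}\geqslant\varrho^{N^2}.
\end{equation}

Case 1: $v=\infty$.
Let the cluster in \eqref{hyp} be $I_\infty(H)\cap[A,\frac98A)$, so that $1\leqslant A\leqslant H$.
Substitute $x=x_1+Az/2$.
The functions
\[
\log(x+b_i)=\log a_{i,1}+\log\Big(1+\frac{Az}{2a_{i,1}}\Big)
\]
are holomorphic for $|z|<2$ and have real Taylor coefficients at $z=0$.
For $|z|\leqslant1$ they are bounded by $\log(2H)$, and we have $|x|\leqslant2H$.
Write
\[
F_P(x_1+Az/2)=\sum_{l=0}^\infty f_l(P)z^l.
\]
The real numbers $f_l(P)$ depend linearly on $P$.
If the coefficients of $P$ are at most $Q$ in absolute value, then Cauchy's inequality gives
\[
|f_l(P)|\leqslant G:=KnQ(2H)^n\log^{Bm}(2H)\qquad\text{for all }l\geqslant0.
\]
Cut $[-G,G]$ into $2^{N+1}$ intervals of length $2^{-N}G$.
This cuts $[-G,G]^N$ into $2^{N(N+1)}\leqslant4^{N^2}$ boxes.
By \eqref{count}, there are two distinct polynomials with coefficients in $\{0,\ldots,Q\}$ whose vectors $(f_0,\ldots,f_{N-1})$ lie in the same box.
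Let $P$ be their difference.
Then $|f_l(P)|\leqslant2^{-N}G$ for $l<N$.
Hence, for $|z|\leqslant1/2$,
\[
|F_P(x_1+Az/2)|\leqslant2^{-N}G\sum_{l<N}2^{-l}+G\sum_{l\geqslant N}2^{-l}\leqslant4G\cdot2^{-N}.
\]
In other words, this bound holds on the disc $|x-x_1|\leqslant A/4$.
Since $|x_j-x_1|\leqslant A/8$, that disc contains the disc of radius $A/8\geqslant1/8$ centered at $x_j$.
Therefore, for $k\leqslant2n$,
\[
\left|\frac{F_P^{(k)}(x_j)}{k!}\right|\leqslant4G\cdot2^{-N}\cdot8^{2n}\leqslant2^{-\omega n}\cdot4Kn\log^{Bm}(2H)\cdot4^{Ln}(128H)^n.
\]
For large $n$ we have $4Kn\log^{Bm}(2H)\leqslant e^n$, and \eqref{small} follows with $C_2=9$.

Case 2: $v=p$.
Substitute $x=x_1+pz$ with $z\in\Z_p$.
Since $p\nmid a_{i,1}$, we have
\[
\log_p(x+b_i)=\log_pa_{i,1}+\sum_{l=1}^\infty\frac{(-1)^{l-1}p^l}{l\,a_{i,1}^l}z^l.
\]
The coefficients of this series lie in $\Z_p$ and tend to $0$.
The same is therefore true of
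\[
F_P(x_1+pz)=\sum_{l=0}^\infty f_l(P)z^l.
\]
The vector $(f_0(P),\ldots,f_{N-1}(P))$ takes at most $p^{N^2}$ values modulo $p^N$.
Using \eqref{count} and taking a difference as before, we obtain a nonzero $P\in\mathcal P_n$, with coefficients of absolute value at most $Q$, such that $|f_l(P)|_p\leqslant p^{-N}$ for $l<N$.

By \eqref{hyp}, the number $z_j=(x_j-x_1)/p$ lies in $p\Z$.
We have
\[
\frac{F_P^{(k)}(x_j)}{k!}=p^{-k}\sum_{l\geqslant k}\binom lkf_l(P)z_j^{l-k}.
\]
The terms of the sum with $l<N$ have norm at most $p^{-N}$, and those with $l\geqslant N$ have norm at most $p^{k-N}$.
So for $k\leqslant2n$ the left-hand side has norm at most $p^{2k-N}\leqslant2^{-\omega n}p^{4n}$.
This gives \eqref{small} with $C_2=4\log p$.
\end{proof}

\section{The nonvanishing property}\label{Sect_nonv}

The polynomial of Lemma \ref{lem_aux} is not explicit, so we need a statement that holds for every nonzero polynomial.
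The proof below is a simple case of the determinant argument behind Shidlovsky's lemma \cite[Chapter 3]{Shi1989}.
It is the only place where we use that there are as many as $K$ points $x_j$.

\begin{lemma}\label{lem_nonv}
Let $n\geqslant(B+1)K$, and let $P\in\mathcal P_n$ be nonzero.
Then there is an index $j\in\{1,\ldots,K\}$ such that the constant polynomial $1$ belongs to
\[
\Span_\Q\left\{\Lambda_{j,k}(\bX)~\middle|~0\leqslant k\leqslant2n\right\}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the $\Q(x)$-vector space spanned by all the $\nabla^kP$, $k\geqslant0$.
It is stable under $\nabla$.
Its dimension $s$ satisfies $1\leqslant s\leqslant K$, and $P,\nabla P,\ldots,\nabla^{s-1}P$ is a basis.

We first show that $1\in\mathcal M$.
Order the monomials in $\bX$ by total degree, and lexicographically within each degree.
Choose a nonzero $R\in\mathcal M$ whose leading monomial is as small as possible, and normalize its leading coefficient to be $1$.
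Every monomial of $\nabla R\in\mathcal M$ is smaller than the leading monomial of $R$.
Hence $\nabla R=0$.
Let $g$ be the total degree of $R$ in $\bX$, and let $R_l$ denote the homogeneous part of $R$ of degree $l$.
Suppose that $g\geqslant1$.
The parts of degrees $g$ and $g-1$ of the equation $\nabla R=0$ are
\[
\frac{\partial R_g}{\partial x}=0,\qquad\frac{\partial R_{g-1}}{\partial x}+\sum_{i=1}^B\frac1{x+b_i}\frac{\partial R_g}{\partial X_i}=0.
\]
The first equation says that $R_g\in\Q[\bX]$.
The derivative of a rational function has no residues, and the $b_i$ are distinct.
So, taking the residue at $x=-b_i$ in the second equation, we get $\partial R_g/\partial X_i=0$ for every $i$.
This is impossible for $g\geqslant1$.
Thus $g=0$ and $R=1$.

Next, put $\Pi(x)=\prod_{i=1}^B(x+b_i)$ and $P_k=\Pi^k\nabla^kP$.
The recurrence
\[
P_{k+1}=\Pi\,\nabla P_k-k\,\Pi'P_k
\]
shows that $P_k\in\Z[x,\bX]$ and $\deg_xP_k\leqslant n+kB$.
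The polynomials $P_0,\ldots,P_{s-1}$ form a basis of $\mathcal M$.
Hence the $s\times K$ matrix of their coefficients with respect to the monomials in $\bX$ has a nonzero $s\times s$ minor $\Delta(x)\in\Z[x]$, and
\begin{equation}\label{degDelta}
\deg\Delta\leqslant K(n+KB).
\end{equation}
Since $1\in\mathcal M$, Cramer's rule expresses $\Delta$ as a linear combination of $P_0,\ldots,P_{s-1}$ with coefficients in $\Q[x]$.
Therefore
\begin{equation}\label{Delta}
\Delta(x)=\sum_{k=0}^{s-1}U_k(x)\,\nabla^kP\qquad\text{with }U_k\in\Q[x].
\end{equation}

By \eqref{degDelta}, at one of the $K$ distinct points $x_j$ the order of vanishing $\nu$ of $\Delta$ is at most $n+KB$.
Apply $\nabla^\nu$ to \eqref{Delta}, use the Leibniz rule, and put $x=x_j$.
We find that the nonzero rational number $\Delta^{(\nu)}(x_j)$ is a $\Q$-linear combination of the polynomials $(\nabla^kP)(x_j,\bX)$ with
\[
k<s+\nu\leqslant n+(B+1)K\leqslant2n.
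\]
These polynomials are rational multiples of the $\Lambda_{j,k}$, which proves the lemma.
\end{proof}

\section{Dimension estimates}\label{Sect_dim}

\subsection{Lower bounds}

\begin{proposition}\label{prop_points}
There is a constant $c\in(0,1]$, depending only on $v$, such that under the assumptions of \S\textup{\ref{Sub_param}} we have
\[
\max_{1\leqslant j\leqslant K}h_m(\bl_j)\geqslant c\,\sqrt{\frac{m^B}{B\log H}}.
\]
\end{proposition}

\begin{proof}
For each large $n$, take the polynomial $P$ of Lemma \ref{lem_aux}, and then an index $j$ as in Lemma \ref{lem_nonv}.
Some index $j$ occurs for infinitely many $n$.
We fix this $j$ and keep only these $n$.

Consider the linear forms $\Lambda_{j,k}$ with $0\leqslant k\leqslant2n$.
By Lemma \ref{lem_arith}, for large $n$ their coefficients are integers of absolute value at most $e^{C_3Ln}$.
By \eqref{value}, \eqref{small} and $|\delta_{n,j}|_v\leqslant e^{9Ln}$, we have
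\[
|\Lambda_{j,k}(\bl_j)|_v\leqslant\exp\big(-(\omega\log2-C_4L)n\big),\qquad C_4=C_2+9.
\]
By Lemma \ref{lem_nonv}, the $\Q$-span of the numbers $\Lambda_{j,k}(\bl_j)$ contains $1$.
We apply Lemma \ref{criterion} to the $K$ monomials in $\bl_j$ with exponents less than $m$, and obtain
\[
C_3L\cdot h_m(\bl_j)\geqslant\omega\log2-C_4L.
\]
Since $h_m(\bl_j)\geqslant1$ and $\omega\geqslant\frac12\sqrt{KL}$, it follows that
\[
h_m(\bl_j)\geqslant\frac{\omega\log2}{(C_3+C_4)L}\geqslant\frac{\log2}{2(C_3+C_4)}\sqrt{\frac KL}.\qedhere
\]
\end{proof}

Every sufficiently dense set contains a configuration as in \eqref{hyp}.

\begin{lemma}[cf.\ Erd\H{o}s--Stewart--Tijdeman \cite{EST1988}]\label{lem_EST}
Let $B\geqslant1$, and let $\mathcal A\subset\{1,\ldots,H\}$ have $Z\geqslant2B$ elements.
Then there are integers $0=b_1<b_2<\cdots<b_B$ such that at least $(Z/4)^B/H^{B-1}$ integers $x$ satisfy $x+b_1,\ldots,x+b_B\in\mathcal A$.
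\end{lemma}

\begin{proof}
The set $\mathcal A$ has at least $(Z/2)^B/B!$ subsets $\{a_1<\cdots<a_B\}$.
Send such a subset to $\{a_2-a_1,\ldots,a_B-a_1\}\subset\{1,\ldots,H\}$.
There are at most $H^{B-1}/(B-1)!$ possible images.
So some image occurs at least $(Z/2)^B/(BH^{B-1})\geqslant(Z/4)^B/H^{B-1}$ times.
Different subsets with the same image have different least elements $x=a_1$.
\end{proof}

The next proposition is the form in which the lower bound will be used.

\begin{proposition}\label{prop_dense}
Let $H\geqslant3$ and $m\geqslant B\geqslant1$ be integers.
Let $\mathcal A\subset I_v(H)$ satisfy
\begin{equation}\label{dense}
\#\mathcal A\geqslant4C_1\,m\,H^{1-1/B}\log H.
\end{equation}
Then there are $a_1,\ldots,a_B\in\mathcal A$ such that
\[
h_m(\log_va_1,\ldots,\log_va_B)\geqslant c\,\sqrt{\frac{m^B}{B\log H}}.
\]
\end{proposition}

\begin{proof}
Some cluster contains $Z\geqslant4mH^{1-1/B}$ elements of $\mathcal A$.
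We have $Z\geqslant2B$ and $(Z/4)^B/H^{B-1}\geqslant m^B$.
Applying Lemma \ref{lem_EST} to these $Z$ elements, we obtain integers $b_i$ and $x_j$ that satisfy \eqref{hyp}, with all $a_{i,j}$ in $\mathcal A$.
It remains to apply Proposition \ref{prop_points}.
\end{proof}

\subsection{An upper bound}

\begin{lemma}\label{lem_upper}
Let $\bt\in\CC_v^t$, and suppose that each of $\lambda_1,\ldots,\lambda_g$ \textup{(}$g\geqslant1$\textup{)} is $(D,E)$-algebraic over $\bt$.
Then, for any positive integer $M$, we have
\[
h_M(\lambda_1,\ldots,\lambda_g)\leqslant D^g(gME)^t.
\]
\end{lemma}

\begin{proof}
In the relation satisfied by $\lambda_i$, discard the leading terms in $X$ whose coefficients vanish at $\bt$.
We obtain
\[
A_i(\bt)\lambda_i^{D_i}=\sum_{l=0}^{D_i-1}A_{i,l}(\bt)\lambda_i^l,\qquad A_i(\bt)\neq0,\quad1\leqslant D_i\leqslant D,
\]
where $A_i$ and $A_{i,l}$ are polynomials over $\Q$ of total degree at most $E$.
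By induction on $\mu$, the number $(A_i(\bt)\lambda_i)^\mu$ is a linear combination of $1,\lambda_i,\ldots,\lambda_i^{D_i-1}$ whose coefficients are polynomials in $\bt$, over $\Q$, of total degree at most $\mu E$.
So for $\mu<M$ the same holds for $A_i(\bt)^{M-1}\lambda_i^\mu$, with total degree at most $(M-1)E$.

Consequently, multiplication by the nonzero number $\prod_iA_i(\bt)^{M-1}$ maps the space that defines $h_M(\lambda_1,\ldots,\lambda_g)$ injectively into the $\Q$-span of the numbers
\[
\theta_1^{\nu_1}\cdots\theta_t^{\nu_t}\lambda_1^{l_1}\cdots\lambda_g^{l_g},\qquad0\leqslant\nu_1,\ldots,\nu_t\leqslant g(M-1)E,\quad0\leqslant l_i<D_i.
\]
There are at most $(g(M-1)E+1)^tD^g\leqslant(gME)^tD^g$ such numbers.
\end{proof}

\section{Proofs of Theorems \ref{mainthm}, \ref{mainthm_p} and \ref{thm_rel}}\label{Sect_proof}

We begin with Theorem \ref{thm_rel}, which follows by comparing the two bounds of Section \ref{Sect_dim}.

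\begin{proof}[Proof of Theorem \textup{\ref{thm_rel}}]
Let $\mathcal A$ be the set of $a\in I_v(H)$ such that $\log_va$ is $(D,E)$-algebraic over $\bt$.
Take
\[
B=4r,\qquad m_0=4c^{-1}rD^4E\log H,\qquad m=\lfloor m_0\rfloor+1.
\]
Then $B\leqslant m_0<m\leqslant2m_0$.
Suppose that \eqref{dense} holds.
Proposition \ref{prop_dense} and Lemma \ref{lem_upper} (with $g=4r$, $M=m$ and $t=r-1$) give
\[
\frac{c\,m^{2r}}{\sqrt{4r\log H}}\leqslant D^{4r}(4rmE)^{r-1}.
\]
Hence
\[
m^{r+1}\leqslant c^{-1}(4rD^4E)^r\sqrt{\log H}\leqslant m_0^{r+1},
\]
which contradicts $m>m_0$.
So \eqref{dense} fails, and
\[
\#\mathcal A<8C_1m_0H^{1-\frac1{4r}}\log H=32C_1c^{-1}\cdot rD^4E\,H^{1-\frac1{4r}}\log^2H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \textup{\ref{mainthm}} and \textup{\ref{mainthm_p}}]
Let $(a_1,\ldots,a_r)\in I_v(H)^r$, put $\lambda_i=\log_va_i$, and suppose that $\lambda_1,\ldots,\lambda_r$ satisfy a relation of degree at most $D$.
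Let $s\geqslant1$ be the least index such that $\lambda_1,\ldots,\lambda_s$ satisfy such a relation, say $P(\lambda_1,\ldots,\lambda_s)=0$.
View $P$ as a polynomial in $X_s$.
By the minimality of $s$, none of its nonzero coefficients vanishes at $(\lambda_1,\ldots,\lambda_{s-1})$.
Thus $\lambda_s$ is $(D,D)$-algebraic over $(\lambda_1,\ldots,\lambda_{s-1})$, and hence also over $\bt=(\lambda_i)_{i\neq s}\in\CC_v^{r-1}$.

There are $r$ choices for $s$ and at most $H^{r-1}$ choices for $(a_i)_{i\neq s}$.
For each of them, Theorem \ref{thm_rel} leaves at most $CrD^5H^{1-1/(4r)}\log^2H$ choices for $a_s$, where $C$ depends only on $v$.
Multiplying these three numbers, we obtain \eqref{mainbound}.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor}}]
Take $H=D^{21r}$.
Then \eqref{mainbound} equals $Cr^2H^{r-1/(84r)}\log^2H$.
By the prime number theorem, for large $D$ this is less than the number of $r$-tuples of primes not exceeding $H$.
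\end{proof}

\section{Proof of Theorem \ref{thm_primes}}\label{Sect_primes}

In this section we apply Proposition \ref{prop_dense} to products of exceptional primes.
These products are still dense at a height that is exponential in a power of $y$, and each of them involves only a few primes.

\begin{proof}[Proof of Theorem \textup{\ref{thm_primes}}]
Put $D=y^\eta$ and $E=\exp(y^\eta)$.
Let $\mathcal S$ be the set of primes $q\in I_v(y)$ such that $\log_vq$ is $(D,E)$-algebraic over $\bt$, and suppose that $\#\mathcal S>y^{1-\eta}$.
Throughout the proof, $y$ is large in terms of $v$ and $r$, and the terms $o(1)$ tend to $0$ as $y\to\infty$, uniformly in $\bt$.
Take
\[
u=\lceil y^\eta\rceil,\qquad H=y^u,\qquad B=4r,\qquad m=\left\lceil H^{1/(8r)}\right\rceil.
\]

Let $\mathcal A\subset I_v(H)$ be the set of products of $u$ primes from $\mathcal S$, with repetitions allowed.
By unique factorization and $u\leqslant y^{2\eta}$, we have
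\[
\#\mathcal A\geqslant\frac{(\#\mathcal S)^u}{u!}\geqslant\left(\frac{y^{1-\eta}}u\right)^u\geqslant H^{1-3\eta}.
\]
The right-hand side of \eqref{dense} is $H^{1-1/(8r)+o(1)}=H^{1-5\eta+o(1)}$.
So \eqref{dense} holds, and also $m\geqslant B$.
By Proposition \ref{prop_dense}, there are $a_1,\ldots,a_B\in\mathcal A$ such that
\begin{equation}\label{low}
h_m(\log_va_1,\ldots,\log_va_B)\geqslant\frac{c\,m^{2r}}{\sqrt{4r\log H}}.
\end{equation}

Let $q_1,\ldots,q_g\in\mathcal S$ be the primes dividing $a_1\cdots a_B$, so that $1\leqslant g\leqslant Bu$.
Each $\log_va_i$ is an integer linear combination of $\log_vq_1,\ldots,\log_vq_g$.
Hence every monomial in the $\log_va_i$ with exponents less than $m$ is a polynomial over $\Z$ in $\log_vq_1,\ldots,\log_vq_g$ of total degree less than $Bm$.
By Lemma \ref{lem_upper},
\begin{equation}\label{up}
h_m(\log_va_1,\ldots,\log_va_B)\leqslant h_{Bm}(\log_vq_1,\ldots,\log_vq_g)\leqslant D^{Bu}(B^2umE)^{r-1}.
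\end{equation}
Now $D^{Bu}=H^{4r\eta}=H^{1/10}$, while $u$ and $E$ are both at most $e^u=H^{1/\log y}$.
Combining \eqref{low} and \eqref{up}, we obtain
\[
m^{r+1}\leqslant H^{1/10+o(1)}.
\]
On the other hand, the choice of $m$ gives $m^{r+1}\geqslant H^{1/8}$.
For $y\geqslant y_0(v,r)$ this is a contradiction, and Theorem \ref{thm_primes} is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bak1975} A. Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem{Bom1981} E. Bombieri, \emph{On $G$-functions}, in: Recent Progress in Analytic Number Theory, Vol.~2 (Durham, 1979), Academic Press, 1981, 1--67.

\bibitem{Bru1967} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

\bibitem{CDT2024} F. Calegari, V. Dimitrov and Y. Tang, \emph{The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}, arXiv:2408.15403.

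\bibitem{Chu2026} G. V. Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.

\bibitem{EST1988} P. Erd\H{o}s, C. L. Stewart and R. Tijdeman, \emph{Some diophantine equations with many solutions}, Compositio Math. \textbf{66} (1988), 37--56.

\bibitem{Fis2026} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

\bibitem{Gal1974} A. I. Galochkin, \emph{Lower bounds of polynomials in the values of a certain class of analytic functions}, Mat. Sb. (N.S.) \textbf{95} (1974), 396--417.

\bibitem{Han1972} D. Hanson, \emph{On the product of the primes}, Canad. Math. Bull. \textbf{15} (1972), 33--37.

\bibitem{LJZ2026} J. Liu, K. Jiang and P. Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.

\bibitem{RW1997} D. Roy and M. Waldschmidt, \emph{Approximation diophantienne et ind\'ependance alg\'ebrique de logarithmes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{30} (1997), 753--796.

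\bibitem{Shi1989} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter Studies in Mathematics \textbf{12}, de Gruyter, 1989.

\bibitem{Sie1929} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no.~1.

\bibitem{Wal1981} M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981), 97--127.

\bibitem{Wal2000} M. Waldschmidt, \emph{Diophantine Approximation on Linear Algebraic Groups}, Grundlehren Math. Wiss. \textbf{326}, Springer, 2000.

\end{thebibliography}

\end{document}
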